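\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\para}{\medskip\noindent\refstepcounter{prop}\textbf{\theprop.}\ }
\newcommand{\pf}{\noindent\textsc{Proof:}\ }
\newcommand{\epf}{\hfill$\Box$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Of}{\mathcal{O}_F}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
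\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\charpol}{charpol}

\begin{document}

\begin{center}
{\huge Flatness of the Hilbert-Siegel moduli problem}\\[0.8cm]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\bf Abstract:}
We prove that the moduli stack of polarized abelian schemes with real
multiplication defined by the Kottwitz determinant condition is flat over
$\Z$ and Gorenstein. There is no restriction on the dimension, on the
ramification or on the degree of the polarization. The main step is a proof,
in every characteristic, of the conjecture of Pappas and Rapoport on the
matrix equations attached to the symplectic group.

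\medskip\noindent
\textbf{Keywords:} Hilbert-Siegel varieties, inseparable polarizations,
local models, matrix equations, exotic sheaves

\medskip\noindent
\textbf{Mathematics Subject Classification (2020):} Primary 14G35, 11G18,
14K10; Secondary 14M15, 20G05

\section*{Introduction}

Throughout, $F$ is a totally real number field of degree $g$ with ring of
integers $\Of$. Given integers $n,d\geq1$, let $\M$ be the Deligne-Mumford
stack over $\Spec\Z$ which classifies the following data over a scheme $S$.
\begin{enumerate}
\item An abelian scheme $A$ of relative dimension $gn$, with a ring
homomorphism $\iota:\Of\to\End(A)$ satisfying the Kottwitz condition
\begin{equation}\tag{K}
\charpol(\iota(y);\Lie A)=\prod_{\varphi:F\to\overline\Q}(T-\varphi(y))^n,
\end{equation}
read as an identity of polynomial functions of $y\in\Of$.
\item An $\Of$-linear polarization $\lambda$ of degree $d^2$.
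\end{enumerate}
In characteristic zero (K) is automatic, so it holds on every flat model.
Our main result says that no further condition is ever needed.

\medskip\noindent
\textbf{Theorem 1.} \emph{The stack $\M$ is flat over $\Z$ of pure relative
dimension $gn(n+1)/2$, and it is Gorenstein.}

\medskip\noindent
For $F=\Q$ this is the theorem of Mumford and Norman-Oort \cite{NO}. For
$n=1$ it follows from the work of Deligne and Pappas \cite{DP} and from
Vollaard's theorem \cite{V} that under (K) polarizations deform
automatically. At primes which divide neither $d$ nor the discriminant of
$F$ the stack is smooth \cite{K}. For $n>1$ and a ramified prime $p\nmid d$,
flatness was conjectured by Pappas and Rapoport \cite{PR} and by G\"ortz
(\cite{G} Conjecture 6.2), who proved topological flatness; see also Yu
\cite{Y} on the lifting of separably polarized abelian varieties. Theorem~1
also covers the primes at which ramification and an inseparable polarization
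occur together.

\medskip\noindent
\textbf{Corollary.} \emph{A polarized abelian variety with $\Of$-action and
$\Of$-linear polarization over an algebraically closed field of
characteristic $p$ lifts to characteristic zero if and only if it satisfies
(K).}

\medskip\noindent
If $p$ divides $d$, the special fibre of $\M$ need not be reduced, and the
rank of the alternating form on de Rham homology varies. We therefore use a
local model in which the form is one of the variables. For a ring $R$ put
$H=(\Of\otimes R)^{2n}$, and let $\N(R)$ be the set of pairs $(\F,J)$ as
follows.
\begin{enumerate}
\item $\F\subset H$ is an $\Of\otimes R$-submodule such that $H/\F$ is a
locally free $R$-module satisfying (K).
\item $J$ is an $R$-bilinear form on $H$ with $J(yv,v)=0$ for all
$y\in\Of$, $v\in H$, and with $J(\F,\F)=0$.
\end{enumerate}

\noindent
\textbf{Theorem 2.} \emph{The scheme $\N$ is flat over $\Z$. Its fibres are
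normal and Gorenstein of pure dimension $gn(2n-1)+gn(n+1)/2$.}

\medskip\noindent
For $n=1$ the condition $J(\F,\F)=0$ is vacuous by \cite{V} Theorem 3. For
general $n$, the open part of $\N$ where $J$ is perfect has the
singularities of the local model of Rapoport and Zink \cite{RZ} for a
self-dual lattice.

We deduce Theorem 2 from a statement about matrices. Let $e\geq1$ and
$N=ne$, and regard $\mathbb A^e_\Z$ as the space of monic polynomials $P$ of
degree $e$. Let $X$ be the scheme over $\mathbb A^e_\Z$ of matrices
$$u=\begin{pmatrix}a&b\\0&{}^ta\end{pmatrix},\qquad
a,b\in \mathrm M_N,\quad b\text{ alternating},\quad
\charpol(a)=P^n,\quad P(u)=0 .$$

\noindent
\textbf{Theorem 3.} \emph{The morphism $X\to\mathbb A^e_\Z$ is flat. Its
geometric fibres are irreducible, normal and Gorenstein.}

\medskip\noindent
Pappas and Rapoport conjectured that the fibre over $P=x^e$ is reduced
(\cite{PR} Section 12, see also \cite{PRS}; in characteristic $2$ we read
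``skew-symmetric'' as ``alternating''). The corresponding conjecture for
the matrix $a$ alone was proved by Muthiah, Weekes and Yacobi \cite{MWY} by
Frobenius splitting.

Our method is different. We construct a derived complete intersection $\X$
over $X$, modelled on the splitting models of \cite{PR} and on the inductive
construction of Kraft and Procesi \cite{KP}. We then show that it has no
higher cohomology with coefficients in certain exotic sheaves in the sense
of Bezrukavnikov \cite{B}. These are defined by the braid group action of
Bezrukavnikov and Riche \cite{BR}, and we pass to partial flags by the twist
used by Achar, Cooney and Riche \cite{ACR}. The main new point is
Lemma~\ref{cross}: a vanishing which is obvious at the last step of a
symplectic flag persists when one eigenvalue is moved across a block of
equal eigenvalues. The equations of $X$ are then read off from the vanishing
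theorem.

Section 1 contains the linear algebra and the conventions. In Section 2 we
derive Theorems 1 and 2 from Theorem 3. The splitting model and the braid
functors are introduced in Section 3, the vanishing theorem is proved in
Section 4, and Section 5 contains the proof of Theorem 3.

\section{Notations and first properties}

\para\label{not}
Let $E$ be a locally free module of rank $2N$ with a perfect alternating
form $\langle\cdot,\cdot\rangle$. We write $\fp=\fp(E)$ for the space of
endomorphisms $u$ with $\langle uv,v\rangle=0$ for all $v$. It is identified
with $\wedge^2E$ by
$v\wedge w\mapsto\langle w,\cdot\rangle v-\langle v,\cdot\rangle w$.
Every $u\in\fp$ is self-adjoint, and its powers lie in $\fp$. Its Pfaffian
characteristic polynomial $\chi_u$ is monic of degree $N$, and
$\chi_u(u)=0$. If $u$ preserves a Lagrangian $L$, then
$\chi_u=\charpol(u;L)$.

Fix $L$ and let $\fq\subset\fp$ be the subspace of those $u$ which preserve
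$L$. Put
$$Y=\{(P,u)\in\mathbb A^e\times\fp\mid \chi_u=P^n,\ P(u)=0\}.$$
Then $X=Y\cap(\mathbb A^e\times\fq)$. Let $X^\circ\subset X$ be the open
subscheme on which $L$ is locally free over $\cO[x]/(P)$, with $x$ acting by
$u$. It contains all points at which $P$ is separable.

\begin{lem}\label{push}
Let $H$ be a vector bundle with an alternating form $J$, and let $\F$ be an
isotropic subbundle. Up to unique isomorphism there is one triple
$(E,L,\gamma)$, consisting of a symplectic bundle $E$, a Lagrangian $L$ and
a map $\gamma:H\to E$, such that $\gamma$ pulls back the form of $E$ to $J$
and induces an isomorphism $H/\F\to E/L$.
\end{lem}

\pf Put $L=(H/\F)^\vee$ and
$E=(L\oplus H)/\{(J(z,\cdot),-z)\mid z\in\F\}$, with the form
$\langle(l,v),(l',v')\rangle=l(v')-l'(v)+J(v,v')$. For any other triple the
surjection $L\oplus H\to E$ induces an isomorphism with this one.\epf

\begin{lem}\label{dim}
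Put $c=en^2+e\binom n2$. The morphism $X^\circ\to\mathbb A^e_\Z$ is smooth,
and its geometric fibres are irreducible of codimension $c$ in $\fq$. The
fibres of $X\setminus X^\circ$ have codimension at least $c+2$ in $\fq$.
\end{lem}

\pf View $b$ as an alternating tensor in $L\otimes L$, and let $x,y$ act by
$a\otimes1$ and $1\otimes a$. The upper right block of $P(u)$ is $Db$, where
$D=(P(x)-P(y))/(x-y)$. Put $O=\cO[x]/(P)$. On $O\otimes O$ the image of $D$
is a direct summand of rank $e$, and $D$ kills the alternating tensors.
Hence $X^\circ$ is a vector bundle over the smooth homogeneous space
$\GL_N/\GL_n(O)$, cut out by $e\binom n2$ independent linear equations in
$b$. This proves the first claim.

For the second, we may scale $u$ and the roots of $P$, so by semicontinuity
it is enough to treat $P=x^e$ over a field. Let $a$ have Jordan blocks of
sizes $\mu_i\leq e$, and let $n+c_r$ be the number of blocks of size
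$\geq r$. Then $c_1+\dots+c_e=0$, and the conjugacy class of $a$ has
codimension $\sum_r(n+c_r)^2$. On $k[x,y]/(x^{\mu_i},y^{\mu_j})$ the operator
$D$ has rank $(\mu_i+\mu_j-e)_+$, and
$$\sum_{i,j}(\mu_i+\mu_j-e)_+=\sum_r(n+c_r)(n+c_{e+1-r}).$$
Counting only the pairs $i<j$, we see that the stratum has codimension at
least
$$c+\sum_rc_r^2+\tfrac12\sum_rc_rc_{e+1-r}
+\tfrac12\Bigl(N-\sum_i(2\mu_i-e)_+\Bigr).$$
Outside $X^\circ$ the two middle terms add up to at least
$\frac12\sum c_r^2\geq1$, and the last term is positive.\epf

\para\label{good}
Let $k$ be algebraically closed, $E=k^{2N}$ and $G=\Sp(E)$. We call a
bounded complex $C$ of rational $G$-modules \emph{good} if
$H^i(G,W\otimes C)=0$ for all $i>0$ and all tensor products $W$ of exterior
powers of $E$. Extensions of good complexes are good. We need two facts.
\begin{enumerate}
\item[(G1)] A good complex has no cohomology in positive degrees.
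\item[(G2)] Every rational $G$-module is the sum of the images of the
$G$-maps from the modules $E^{\otimes m}$ to it.
\end{enumerate}
In characteristic zero they are clear. In characteristic $p$ they follow
from tilting theory (\cite{J} II.4 and II.E). Indeed, the $\wedge^iE$ are
tilting \cite{AR}, so every tilting module is a summand of a sum of modules
$W$. The module $k[G]$ is a union of finite-dimensional modules with a good
filtration, and each of these has a finite left resolution by tilting
modules. As $C=R\Gamma(G,k[G]\otimes C)$, this gives (G1). If $M$ is
finite-dimensional and $St$ is a sufficiently large Steinberg module, then
$M\otimes St$ is tilting by Kempf's theorem. So $M$ is a quotient of the
tilting module $M\otimes St\otimes St$, and (G2) follows because each $W$ is
a quotient of a tensor power of $E$.

We call a map of $G$-modules \emph{strongly surjective} if it is surjective
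after applying $(E^{\otimes m}\otimes-)^G$, for every $m\geq0$. By (G2) such
a map is surjective.

\section{Abelian schemes with real multiplication}

In this section we assume Theorem 3. Fix a prime $p$, put
$k=\overline{\mathbb F}_p$, and write
$$\Of\otimes W(k)=\prod_\tau O_\tau,\qquad O_\tau=W(k)[x]/(P_\tau),$$
with Eisenstein polynomials $P_\tau$ of degree $e_\tau$. We have
$\sum e_\tau=g$.

\para\textsc{Proof of Theorem 2:}
Over $W(k)$ the scheme $\N$ is a product indexed by $\tau$. We treat one
factor and drop $\tau$ from the notation. Condition (K) says that $x$ has
characteristic polynomial $P^n$ on $H/\F$. Apply Lemma \ref{push} to a point
$(\F,J)$. Then $x$ acts on $E$ by an element $u\in\fp(E)$ which preserves
$L$, with $P(u)=0$ and $\charpol(u;L)=P^n$. Conversely, let $(E,L,u)$ have
these properties, and let $\gamma:H\to E$ be an $O$-linear map such that
$H\to E/L$ is surjective. Then $\gamma^{-1}(L)$ and the pulled back form
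define a point of $\N$. By Lemma \ref{push} the two constructions are
mutually inverse.

To give $\gamma$ is to give $2n$ sections of $E$. So our factor of $\N$ is
open in a vector bundle of rank $4nN$ over the quotient stack of $X_P$ by
the stabilizer of $L$ in $\Sp(E)$. This stabilizer is smooth of dimension
$\dim\fq+N$. Theorem 3 gives all claims, and the relative dimension is
$4nN-N-c=en(2n-1)+en(n+1)/2$.\epf

\begin{prop}\label{NO}
We have $\dim\M_k\leq gn(n+1)/2$.
\end{prop}

\pf Over an \'etale chart of $\M_k$, let $Z$ be the scheme which
parametrizes an $x$-stable complete flag in each $\tau$-component of the
Hodge filtration of $H^1_{dR}$. By (K) this component has rank $ne_\tau$.
At any point, every refinement of its filtration by the kernels of
$x,\dots,x^{e_\tau}$ is $x$-stable. By convexity the fibres of $Z$ therefore
have dimension at least $g\binom n2$. It suffices to show $\dim Z\leq gn^2$.

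Let $\kappa$ be the residue field at a generic point of $Z$, and let $C$ be
a Cohen ring of $\kappa$ with a Frobenius lift $\sigma$. The module
$\Der(C)$ of continuous derivations is free of rank
$\operatorname{trdeg}_k\kappa$. The crystalline cohomology
$\Lambda=\bigoplus\Lambda_\tau$ of $A_\kappa$ in degree one has a connection
$\nabla$, and $\Lambda_\tau$ is a lattice of rank $2n$ over the discrete
valuation ring $O_\tau\otimes_{W(k)}C$. The polarization gives a
nondegenerate horizontal alternating form on each $\Lambda_\tau[1/p]$. Let
$\Lambda^+\supset\Lambda$ be $p^{-1}$ times the preimage of the Hodge
filtration. Frobenius induces an isomorphism
$\sigma^*\Lambda^+_\tau\to\Lambda_{\sigma\tau}$ which multiplies the form by
$p$.

Any lattice $M\subset\Lambda_\tau[1/p]$ is an orthogonal sum of planes on
which the form has valuations $\alpha_1\geq\dots\geq\alpha_n$. Put
$w(M)=\sum(i-1)\alpha_i$. Then
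\begin{equation}\tag{\ref{NO}.1}
w(\Lambda_\tau^+)=w(\Lambda_{\sigma\tau})-e_\tau\tbinom n2 .
\end{equation}
The flag joins $\Lambda_\tau$ to $\Lambda_\tau^+$ in $ne_\tau$ steps of the
form $M\subset M'=M+\langle x^{-1}v\rangle$, $v\in M$. Consider one step.
The space $M/xM$ is filtered by the images $\mathrm{Fil}^\alpha$ of
$M\cap x^\alpha M^\vee$, and $\mathrm{Fil}^\alpha$ is spanned by the planes
with $\alpha_i\geq\alpha$. Let $\alpha$ be maximal such that the class of
$v$ lies in $\mathrm{Fil}^\alpha$, and let $2m=\dim\mathrm{Fil}^\alpha$. We
may take $v$ in the sum of the first $m$ planes. Then $v$ lies in a plane of
valuation $\alpha=\alpha_m$ which is an orthogonal summand of $M$. Hence
$w(M')=w(M)-(m-1)$.

If $\nabla_\partial$ preserves $M$, it preserves $\mathrm{Fil}^\alpha$. It
then preserves $M'$ if and only if the class of $\nabla_\partial v$ in
$\mathrm{Fil}^\alpha/\kappa v$ vanishes. This is a $C$-linear condition on
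$\partial$, of colength at most
$$2m-1=1+2\bigl(w(M)-w(M')\bigr).$$
Sum over all steps and all $\tau$. By (\ref{NO}.1), the derivations which
preserve all lattices of all chains form a submodule of colength at most
$gn+2g\binom n2=gn^2$.

Let $\partial$ be such a derivation. Its reduction has zero Kodaira-Spencer
class, so it is tangent to the fibre of $Z$ over $\M_k$. It also preserves
the flags, so it is zero. The submodule is thus contained in $p\Der(C)$, and
$\operatorname{trdeg}_k\kappa\leq gn^2$.\epf

\para\textsc{Proof of Theorem 1:}
It is enough to consider the complete local ring at a point
$(A,\iota,\lambda)\in\M(k)$. Let $R$ be the universal deformation ring of
$(A,\iota)$ subject to (K), with maximal ideal $\mathfrak m$. The de Rham
homology $H$ of the universal deformation is free of rank $2n$ over
$\Of\otimes R$. For a suitable basis, the Hodge filtration $\F$ identifies
$R$ with a complete local ring of the scheme of submodules satisfying (K)
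(\cite{RZ} Chapter 3, compare \cite{DP} Section 3). The complete local ring
of $\M$ is $R/I$, where $I$ defines the locus to which $\lambda$ extends.

The kernel of $R/\mathfrak mI\to R/I$ has square zero. By crystalline
functoriality, $\lambda$ defines a bilinear form $J_\lambda$ on
$H\otimes R/\mathfrak mI$. It satisfies $J_\lambda(yv,v)=0$ for $y\in\Of$,
also when $p=2$. Indeed, over $R/I$ the symmetric homomorphism
$\lambda\iota(y)$ comes from a line bundle, and its form is given by the
first Chern class of that bundle in $H^2=\wedge^2H^1$ (\cite{BBM} 5.1). By
the theorem of Grothendieck-Messing \cite{Me}, the ideal $I/\mathfrak mI$ is
generated by $J_\lambda(\F,\F)$.

The forms $J$ with $J(yv,v)=0$ make up an affine space of dimension
$r=gn(2n-1)$. So we can lift $J_\lambda$ to such a form $\tilde J$ over $R$.
By Nakayama's lemma $\tilde J(\F,\F)$ generates $I$. Therefore $R/I$ is the
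quotient of a complete local ring $R'$ of $\N_{W(k)}$ by the $r$ equations
$J=\tilde J$. By Theorem 2 the ring $R'$ is Gorenstein of dimension
$1+r+gn(n+1)/2$. By Proposition \ref{NO} these $r$ equations together with
$p$ form a regular sequence in $R'$. Hence $R/I$ is Gorenstein, flat over
$W(k)$ and of the stated dimension.\epf

\noindent
The corollary follows, because every point of a flat scheme of finite type
over a complete discrete valuation ring lifts over a finite extension.

\section{The splitting model and the braid functors}

From now on $k$ is any algebraically closed field. Put $S=k[t_1,\dots,t_e]$
and $P=\prod(x-t_j)$, and let $S_0\subset S$ be the ring of symmetric
polynomials. All schemes are base changed to $S$. Functors between derived
categories are derived. We say that an object is \emph{generated} by a
family if it lies in the thick subcategory spanned by it, and that it is
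\emph{filtered} by the family if it is an iterated extension of its members.

\para
Let $\B=\B(E)$ be the smooth $S$-scheme of pairs $(u,L_\bullet)$, where
$u\in\fp$ and $L_1\subset\dots\subset L_N=L$ is a $u$-stable complete
isotropic flag. Let $D(\B)$ be the bounded derived category of
$G$-equivariant coherent sheaves. We put
$$V=E/L=L^\vee,\qquad \cO(\mu)=\bigotimes_i(L_i/L_{i-1})^{-\mu_i}
\quad(\mu\in\Z^N),\qquad \ell=\cO(\eps_N)\subset V .$$
The positive roots are $\eps_i\pm\eps_m$ for $i<m$, and $2\eps_i$. Let
$h:\B\to\B^\flat$ be the map which forgets $L_N$. On a symplectic plane every
element of $\fp$ is a scalar. So $h$ is the bundle of all lines in
$E_2=L_{N-1}^\perp/L_{N-1}$.

We divide the indices $1,\dots,N$ into consecutive \emph{blocks} of length
$n$, and put
$$\rho=(n,\dots,2,1,\ n,\dots,2,1,\ \dots,\ n,\dots,2,1).$$

\para\label{split}
We define a derived closed subscheme $\X_j\subset\B(E)$ for $\dim E=2jn$,
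by induction on $j\leq e$, starting with $\X_0=\Spec S$. For the moment let
$N=jn$ and $N'=N-n$. Let $i:\Y\hookrightarrow\B$ be the smooth subscheme on
which $u$ acts on $L_{N'}^\perp/L_{N'}$ by the scalar $t_j$.

On $\Y$ the subbundle $L_{N'}^\perp\subset E$ is isotropic for the form
$\langle(u-t_j)\cdot,\cdot\rangle$. Lemma \ref{push} gives a symplectic
bundle $E'$ of rank $2N'$ with Lagrangian $(E/L_{N'}^\perp)^\vee=L_{N'}$, and
a map $\gamma:E\to E'$. Its adjoint $\gamma^*$ is the identity on $L_{N'}$,
and $\gamma^*\gamma=u-t_j$. Put $u'=t_j+\gamma\gamma^*\in\fp(E')$. It agrees
with $u$ on $L_{N'}$. So $(E',u',L_1,\dots,L_{N'})$ defines a morphism of
stacks
$$q:[\Y/G]\longrightarrow[\B'/G'],$$
where the primes refer to dimension $2N'$. Let $\X_j$ be the derived
preimage of $\X_{j-1}$ under $q$. Put
$$\cS_j=\cO_{\X_j}\otimes\cO(-\rho)\in D(\B),\qquad
\Psi(\G')=i_*q^*\G'\otimes\cO(0,\dots,0,-n,\dots,-1).$$
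Then $\cS_j=\Psi(\cS_{j-1})$. We write $\X=\X_e$ and $\cS=\cS_e$. The
following properties hold by induction.
\begin{enumerate}
\item[a)] Locally $\X$ is a derived zero locus of $en^2$ equations in $\B$.
Of these, $N$ have weight $0$ and fix the diagonal entries of $u|_L$. The
others have the weights $\eps_i\pm\eps_m$, with $i<m$ in one block.
Accordingly $\cO_\X$ is filtered by objects $\cO(\mu)[r]$, where $\mu$ is the
sum of the weights of $r$ distinct equations.
\item[b)] On the classical scheme underlying $\X$ we have $\chi_u=P^n$ and
$P(u)=0$. For the latter use $(u-t_j)Q(u)=\gamma^*Q(u')\gamma$, valid for
any polynomial $Q$.
\item[c)] The construction makes sense for the partial flags
$L_n\subset L_{2n}\subset\dots\subset L$ and then gives a derived scheme
$\overline\X$. On it $u$ acts by $t_j$ on $L_{jn}/L_{(j-1)n}$, and
$\X\to\overline\X$ is the bundle of all refinements to a complete flag.
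\end{enumerate}
Call an object of $D(\B)$ \emph{small} if it is generated by line bundles
$\cO(\mu)$ with $-n\leq\mu_i\leq n-2$ for all $i$. For a weight occurring in
a), the entry at the $r$-th place of a block lies between $-(r-1)$ and
$2(n-r)+(r-1)$. Subtracting $n+1-r$, we see that all $\cS_j$ are small.

\para\label{braid}
For $1\leq s<N$ let $\pi_s:\B\to\B^s$ be the map which forgets $L_s$. Define
$T_s$ by the triangle
$$T_s\G\longrightarrow\pi_s^*\pi_{s*}\G\longrightarrow\G .$$
We describe its kernel. Put $R=L_{s+1}/L_{s-1}$ and $U=L_s/L_{s-1}$, and let
$y$ be the eigenvalue of $u$ on $R/U$. A second line $U'\subset R$ is
$u$-stable if and only if the composite of $u-y:U'\to U$ and $U\to R/U'$
vanishes. So $\B\times_{\B^s}\B$ is the sum of two divisors in
$\mathbb P(R)$, namely the diagonal and
$$Z_s=\{\,u-y:U'\to U\text{ vanishes}\,\}.$$
The kernel of $T_s$ is the line bundle $U\otimes U'\otimes\det R^{-1}$ on
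$Z_s$.

This kernel comes by smooth base change from the Grothendieck resolution of
$\mathfrak{sl}_N^*$. There it is inverse to $\cO_{Z_s}$, and the kernels
$\cO_{Z_s}$ satisfy the braid relations in every characteristic (\cite{BR}
Sections 1.3 and 1.5). Hence reduced expressions define functors $T_w$ for
$w\in\mathfrak S_N$. We also write $s$ for the transposition $(s,s+1)$. The
following properties come directly from the definition.
\begin{enumerate}
\item[(T1)] $T_s$ commutes with tensoring by objects pulled back from
$\B^s$, and $R\Gamma(T_s\G\otimes\G')\cong R\Gamma(\G\otimes T_s\G')$. For
$s<N'$ it commutes with $\Psi$, by base change.
\item[(T2)] $T_s\cO(\mu)$ is generated by the $\cO(\mu')$ with $\mu'$ on the
segment $[\mu,s\mu]$. If $\mu_s\geq\mu_{s+1}$, there is a map
$\cO(s\mu)\to T_s\cO(\mu)$ whose cone involves only points strictly between
$\mu$ and $s\mu$. It is an isomorphism if $\mu_s-\mu_{s+1}\in\{0,1\}$.
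\end{enumerate}
For (T2) we may take $\cO(\mu)=U^{-m}$. Over the second factor, $Z_s$ is the
zero locus of a map $U\to U'$. So $T_s\cO(\mu)\otimes\det R$ is the direct
image of the complex $[U^{2-m}\to U^{1-m}\otimes U']$ on $\mathbb P(R)$, and
one reads off the weights. In particular $T_s$ preserves small objects.

For $\nu\in\Z^N$ let $\nu^+$ be its decreasing rearrangement, choose $w$
with $w\nu^+=\nu$, and put
$$\nabla_\nu=T_w\cO(\nu^+).$$
By (T2) this does not depend on $w$, and
\begin{equation}\tag{\ref{braid}.1}
T_s\nabla_\nu\cong\nabla_{s\nu}\qquad\text{if }\nu_s\geq\nu_{s+1}.
\end{equation}

\begin{lem}\label{pieri}
For $I\subset\{1,\dots,N\}$ put $\eps_I=\sum_{m\in I}\eps_m$.
\begin{enumerate}
\item[a)] The object $\wedge^iV\otimes\nabla_\nu$ is filtered by the
$\nabla_{\nu+\eps_I}$, and $\wedge^iL\otimes\nabla_\nu$ is filtered by the
$\nabla_{\nu-\eps_I}$, where $|I|=i$.
\item[b)] Suppose that $\nu_N$ is a smallest entry of $\nu$. Then
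$(V/\ell)\otimes\nabla_\nu$ is filtered by the $\nabla_{\nu+\eps_m}$ with
$m<N$, and $\ell\otimes\nabla_\nu\cong\nabla_{\nu+\eps_N}$.
\end{enumerate}
\end{lem}

\pf Take $w$ of minimal length. In case b) it fixes $N$. In all cases
tensoring by the given bundle commutes with $T_w$, and its tensor product
with $\cO(\nu^+)$ is filtered by line bundles $\cO(\mu)$ with
$\mu=\nu^+\pm\eps_I$. By (T2) we have $\cO(\mu)=T_y\cO(\mu^+)$ for some $y$
which fixes $\nu^+$. Since $w$ is minimal, $T_wT_y=T_{wy}$. So
$T_w\cO(\mu)=\nabla_{w\mu}$.\epf

\section{A vanishing theorem}

For $\G\in D(\B)$ put $\HH(\G)=R\Gamma(\B,\G\otimes\cS)$. This is a bounded
complex of rational $G$-modules.

\begin{lem}\label{block}
Let $\V$ be a tensor product of exterior powers of $V$, $L$, $V/\ell$ and
$\ell$.
\begin{enumerate}
\item[a)] Suppose that $\nu_i=\nu_m$ for two indices $i<m$ in one block. If
$V/\ell$ or $\ell$ occurs in $\V$, suppose also that $m<N$. Then
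$\HH(\V\otimes\nabla_\nu)=0$.
\item[b)] $\HH(\V\otimes\nabla_\rho)\cong R\Gamma(\X,\V)$.
\end{enumerate}
\end{lem}

\pf a) Let $i\leq s<m$. By \ref{split} c), and because
$\rho_s-\rho_{s+1}=1$, we have $\pi_{s*}\cS=0$. Hence $T_s\cS=\cS[-1]$. By
(T1) and (\ref{braid}.1),
$$\HH(\V\otimes\nabla_{s\nu})\cong\HH(\V\otimes\nabla_\nu)[-1]
\qquad\text{if }\nu_s\geq\nu_{s+1}.$$
So we may assume that the two equal entries are adjacent. Then the bounded
complex $\HH(\V\otimes\nabla_\nu)$ is isomorphic to its shift, hence zero.

b) Put $\|\mu\|^2=\sum(\mu_i-\frac{n+1}2)^2$. The definition of
$\nabla_\rho$ involves only $\mathfrak S_{N-1}$. By (T2) there is a map
$\cO(\rho)\to\nabla_\rho$ whose cone is generated by line bundles $\cO(\mu)$
with $\|\mu\|<\|\rho\|$, with all $\mu_i\geq1$ and $\mu_N=1$. By induction
on the norm it is also generated by the $\nabla_\mu$ for such $\mu$. On each
block, with the index $N$ removed from the last one, $\rho$ has the least
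norm among tuples of distinct integers. So a) applies to every such
$\mu$.\epf

\begin{lem}\label{cross}
Use the notation of \ref{split}, with $N=jn$ and $j\geq2$. If
$\G'\in D(\B')$ is small and $h'_*\G'=0$, then
$$h_*\,T_{N-1}\cdots T_{N'+1}T_{N'}\,\Psi(\G')=0 .$$
\end{lem}

\pf Put $\Lambda=L_{N'}/L_{N'-1}$. It is the tautological line bundle of
$h'$, so $\G'\cong\Lambda\otimes h'^*h'_*(\G'\otimes\Lambda^{-1})$. As $\G'$
is small, it is generated by objects
$\Lambda\otimes\Theta\otimes\cO(\mu)$, where $\mu\in\Z^{N'-1}$ and $\Theta$
is the bundle attached to $E'_2$ by a representation of $\SL_2$ with weights
in $[-(n-1),n-1]$. The factor $\cO(\mu)$ commutes with all functors
involved. So we may assume $\G'=\Lambda\otimes\Theta$.

We will use the following fact. Let $\Lambda\to R$ be a map to a bundle of
rank two, and let $\beta$ be the projection from the derived zero locus of
$\Lambda\to R/U$ in the bundle of lines $U\subset R$. The Koszul complex
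shows that
\begin{equation}\tag{\ref{cross}.1}
\cO\xrightarrow{\ \sim\ }\beta_*\cO,\qquad
\Lambda\xrightarrow{\ \sim\ }\beta_*U .
\end{equation}
Note also that an object on $\B$ or $\B^\flat$ vanishes if its direct image
in the product of $\fp$ with the flag variety does.

\emph{Step 1.} Put $\bar E=L_{N'-1}^\perp/L_{N'-1}$, of rank $2n+2$, and let
$\bar u$ be the endomorphism of $\bar E$ induced by $u-t_j$. For
$0\leq r\leq n$ let $\Y_r$ be the smooth scheme of the following data: an
element $u$ with a stable isotropic flag $L_1\subset\dots\subset L_{N'-1}$,
a complete isotropic flag $U_1\subset\dots\subset U_{n+1}$ in $\bar E$, and a
line $\Lambda\subset U_{r+1}$, such that
$$\bar u(\Lambda^\perp)\subset\Lambda,\qquad \bar u(U_r)=0 .$$
The flag $U_\bullet$ is stable, so forgetting $\Lambda$ gives a map
$\iota_r:\Y_r\to\B$. We have $\Y_0=\Y$. The bundle $\Theta$ does not depend
on $U_\bullet$, so it is defined on each $\Y_r$. With $g_i=U_i/U_{i-1}$ put
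$$\K_r=\Theta\otimes\Lambda^{r+1-n}\otimes\bigotimes_{i\leq r}g_i^{\,n+1-i}
\otimes g_{r+1}^{\,n-r}\otimes\bigotimes_{i\geq r+2}g_i^{\,n+2-i}.$$
Then $\Psi(\G')=\iota_{0*}\K_0$. We claim that
$$T_{N'+r}\,\iota_{r*}\K_r\cong\iota_{r+1*}\K_{r+1}\qquad(0\leq r<n).$$

Put $R=U_{r+2}/U_r$ and $U=g_{r+1}$. The bundles $g_{r+1}$ and $g_{r+2}$
have the same exponent in $\K_r$, so $\K_r$ does not depend on $U$. The
eigenvalue of $u$ on $R/U$ is $t_j$. By \ref{braid} the left hand side is
the direct image of
$$\K_r\otimes U\otimes U'\otimes\det R^{-1}$$
from the derived zero locus, in the bundle of lines $U'\subset R$ over
$\Y_r$, of the composite
$$U'\xrightarrow{\ \bar u\ }\Lambda\longrightarrow U .$$
Restrict to the zero locus of the first arrow. The fibre of the restriction
map is the complex $[\Lambda\to U]$ tensored with a bundle which does not
depend on $U$. Forgetting $U$ is a morphism $\beta$ as above, so by
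(\ref{cross}.1) this fibre has zero direct image. On the zero locus of the
first arrow, forgetting $U$ gives $\Y_{r+1}$, with $U'$ as the new
$g_{r+1}$, and it replaces the factor $U$ by $\Lambda$. Since
$\K_r\otimes\Lambda\otimes U'\otimes\det R^{-1}=\K_{r+1}$, the claim
follows.

\emph{Step 2.} It remains to show $h_*\iota_{n*}\K_n=0$. Up to a line bundle
from $\B^\flat$ we have $\K_n=\Theta\otimes\Lambda$. Fix the flag up to
$U_n$ and put $C=U_n^\perp\subset\bar E$, of dimension $n+2$. Forgetting
$U_{n+1}$ is again a morphism $\beta$, for the map $\Lambda\to C/U_n$. The
remaining data are a line $\Lambda\subset C$ and the element $u$. The
conditions on $u$ say that $\bar u$ lies in
$\Lambda\wedge C\subset\wedge^2\bar E$. The map $u\mapsto\bar u$ is smooth.
By flat base change it suffices to prove
$$R\Gamma(Z,\Theta\otimes\Lambda)=0,\qquad
Z=\{(\Lambda,\bar u)\mid\Lambda\subset C,\ \bar u\in\Lambda\wedge C\}.$$

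The map $(v,w)\mapsto(kv,v\wedge w)$ exhibits $Z$ as the quotient of
$(C\setminus0)\times C$ by a Borel subgroup $B$ of $\SL_2$. The associated
bundle of rank two is $E'_2$. Indeed, $\gamma^*$ induces a map
$E'_2\to\bar E$ which is the identity on $\Lambda$, and by
$\gamma^*\gamma=u-t_j$ its second exterior power sends
$\mathrm{id}\in\wedge^2E'_2$ to $\bar u$.

The structure sheaf of $(C\setminus0)\times C$ has cohomology in degrees $0$
and $n+1$. The group $H^0$ is an $\SL_2$-module, as is $\Theta$. So
$H^0\otimes\Theta\otimes\Lambda$ has no $B$-cohomology, because $\cO(-1)$ has
no cohomology on $\mathbb P^1$. The weights of $H^{n+1}$ are $\Lambda^{-m}$
with $m\geq n+2$. So those of $H^{n+1}\otimes\Theta\otimes\Lambda$ are
$\Lambda^{-m}$ with $m\geq2$. For these,
$H^*(B,\Lambda^{-m})=H^*(\SL_2,\mathrm{Sym}^mk^2)=0$.\epf

\noindent
We return to $N=ne$. Call $\nu\in\Z^N$ \emph{admissible} if its entries are
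nonnegative and strictly decreasing on each block.

\begin{thm}\label{van}
If $\nu$ is admissible, then $\HH(\nabla_\nu)$ is good. If moreover some
entry of $\nu$ is zero, then $\HH(\nabla_\nu)=0$.
\end{thm}

\pf Suppose that $\nu$ has a zero entry, and let $jn$ be the position of the
last one. Then $\nabla_\nu=T_{jn}T_{jn+1}\cdots T_{N-1}\nabla_{\nu'}$, where
$\nu'$ is obtained by moving this zero to the end. The object
$\nabla_{\nu'}$ is pulled back along $h$. By (T1) it suffices to show
$$h_*T_{N-1}\cdots T_{jn}\cS=0 .$$
The scheme $\X_j$ is the full preimage of a derived subscheme of $\B^\flat$,
and the last entry of $\rho$ is $1$. Hence $h_*\cS_j=0$. Now apply Lemma
\ref{cross} to the small objects $T_{in-1}\cdots T_{jn}\cS_i$ for
$i=j,\dots,e-1$, using that $\Psi$ commutes with the earlier $T_s$. This
proves the second assertion.

Next we prove $H^{>0}(G,W\otimes\HH(\nabla_\nu))=0$ for all admissible
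$\nu$, by induction on the number of factors of $W$. We may assume that all
$\nu_i\geq1$.

Let $W=k$. The group $H^*(G,R\Gamma(\B,\cO(\mu)))$ is the cohomology of a
Borel subgroup with coefficients in the functions of $u$, twisted by $\mu$.
The weights of these functions, and of the functions on the unipotent
radical, are sums of positive roots. So the group vanishes unless $-\mu$ is
a sum of positive roots. If $\nu\neq\rho$, then $\sum\nu_i>\sum\rho_i$. So
$\nabla_\nu\otimes\cS$ is generated by line bundles with $\sum\mu_i>0$, and
all cohomology vanishes. If $\nu=\rho$, use Lemma \ref{block} b) and
\ref{split} a). Only the Koszul complex of the $N$ equations of weight zero
contributes, and
\begin{equation}\tag{\ref{van}.1}
R\Gamma(G,R\Gamma(\X,\cO))=S .
\end{equation}

Let $W=W'\otimes\wedge^rE$. On $\B$ the bundle $\wedge^rE$ is filtered by
the $\wedge^{r-i}L\otimes\wedge^iV$. Apply Lemma \ref{pieri} a), first to
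$\wedge^iV$ and then to $\wedge^{r-i}L$. At each of the two stages a weight
which is not strictly decreasing on the blocks has two equal entries in a
block, and it may be discarded by Lemma \ref{block} a). Since all
$\nu_i\geq1$, no negative entry occurs. So $\wedge^rE\otimes\HH(\nabla_\nu)$
is filtered by complexes $\HH(\nabla_\mu)$ with $\mu$ admissible, and the
induction hypothesis applies.\epf

\begin{cor}\label{acyc}
The complex $R\Gamma(\X,\V)$ is good for each of the bundles
$$\V=(\det V)^m,\quad V^{\otimes m},\quad L\otimes V^{\otimes m},\quad
V^{\otimes m}\otimes\ell\otimes(V/\ell)^{\otimes i}\qquad(i,m\geq0).$$
\end{cor}

\pf By Lemma \ref{block} b) the complex is $\HH(\V\otimes\nabla_\rho)$.
Apply Lemma \ref{pieri} to the factors of $\V$ from right to left, and
discard the weights which are not admissible by Lemma \ref{block} a). While
we treat the factors $V/\ell$, the last entry remains $1$ and is smaller
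than the other entries of its block, so both lemmas apply. Now use Theorem
\ref{van}.\epf

\section{The equations of the local model}

Let $\tilde\fp$ be the smooth $S$-scheme of pairs $(u,L)$, with $L$ a
$u$-stable Lagrangian. It is a homogeneous bundle with fibre $\fq$ over the
Lagrangian Grassmannian. Let $\tilde X^\circ\subset\tilde X\subset\tilde\fp$
be the subschemes with fibres $X^\circ\subset X$. Thus $\tilde X$ is the
preimage of $Y$. Let $f:\X\to\tilde\fp$ be the projection, and put
$\R=f_*\cO_\X$.

\begin{prop}\label{CM}
The complex $\R$ is a Cohen-Macaulay sheaf of $\cO_{\tilde X}$-algebras. It
is flat over $S$ and locally isomorphic to its own dualizing module. It is
the (underived) direct image of $\cO_{\tilde X^\circ}$ under the inclusion
of $\tilde X^\circ$. In particular it is obtained by base change from $S_0$.
\end{prop}

\pf The bundle $\det V$ is ample on $\tilde\fp$. By Corollary \ref{acyc} and
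(G1), $\R$ lies in degrees $\leq0$. The map $\B\to\tilde\fp$ is a smooth base
change of the Grothendieck resolution of $\mathfrak{gl}_N$, so its relative
dualizing sheaf is trivial. By \ref{split} a) the determinant of the normal
bundle of $\X$ is $(\det V)^{1-n}$ times the relative canonical bundle of
$\X\to\overline\X$, a map of relative dimension $e\binom n2$. Duality gives
$$R\mathcal Hom(\R,\cO_{\tilde\fp})\cong\R\otimes(\det V)^{1-n}[-c].$$
By \ref{split} b) and Lemma \ref{dim} the support of $\R$ has codimension
at least $c$. So the left hand side lies in degrees $\geq c$. Hence $\R$ is
a sheaf, and it is Cohen-Macaulay of codimension $c$ and self-dual. By
\ref{split} b) it is an $\cO_{\tilde X}$-algebra. Its support has
codimension $\geq c$ in every fibre, so it is flat over $S$.

Over $\tilde X^\circ$ the partial flag is determined, namely
$L_{jn}=\prod_{i>j}(u-t_i)L$. The remaining $e\binom n2$ equations of
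$\overline\X$ are linear in $b$, as their weights show. Their zero locus
lies in the subbundle $\tilde X^\circ$, which has codimension $e\binom n2$
in the variable $b$. So they are independent, and $\overline\X\to\tilde X$
is an isomorphism over $\tilde X^\circ$. The complement of $\tilde X^\circ$
has codimension at least two in the support of $\R$, which gives the last
assertions.\epf

\para
Put $H_m=\Gamma(\tilde\fp,\R\otimes V^{\otimes m})$. Thus $H_0$ is a
$k[Y]$-algebra. Let $\omega\in E\otimes E$ be the symplectic tensor, and put
$\omega_i=(u^i\otimes1)\omega$. An \emph{insertion} is a map
$E^{\otimes(m-2)}\otimes H_0\to E^{\otimes m}\otimes H_0$ which places some
$\omega_i$ in two of the $m$ slots. A \emph{pairing tensor} is a tensor
product of tensors $\omega_i$, placed according to a perfect matching of the
slots. Since $L$ is Lagrangian and $u$-stable, each $\omega_i$ maps to zero
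in $V\otimes V$ on all of $\tilde\fp$.

\begin{prop}\label{ins}
The map $E^{\otimes m}\otimes H_0\to H_m$ is strongly surjective. The sum of
all insertions is a strongly surjective map to its kernel $I_m$.
\end{prop}

\pf Put $H'_m=\Gamma(\R\otimes L\otimes V^{\otimes m})$. By Corollary
\ref{acyc} we have an exact sequence
$$0\to H'_m\to E\otimes H_m\to H_{m+1}\to0$$
of good modules. This gives the first claim by induction, and an exact
sequence
$$0\to E\otimes I_m\to I_{m+1}\to H'_m\to0 .$$
So it suffices to show that the insertions into the first slot and one other
slot define a strongly surjective map
$$\kappa:\bigoplus_{r=1}^m\ \bigoplus_{i=0}^{e-1}H_{m-1}\longrightarrow H'_m.$$
Here the $(r,i)$-component places $u^i\in\End(L)=L\otimes V$ in the slot of
$L$ and in the $r$-th slot of $V^{\otimes m}$. For $m=0$ the source is zero.

First replace $L$ by its quotient $\ell^{-1}$ on $\X$, and use only $i=0$.
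We obtain a map of bundles
$$\kappa_0:\bigoplus_{r=1}^mV^{\otimes(m-1)}\longrightarrow
\ell^{-1}\otimes V^{\otimes m}.$$
Filter $V^{\otimes m}$ by the subbundles spanned by the tensors having a
factor in $\ell$ in one of the first $r$ slots. The cokernel of $\kappa_0$
is $\ell^{-1}\otimes(V/\ell)^{\otimes m}$. It has no cohomology on $\X$,
because it has no direct image under $h$. On the $r$-th graded piece
$\kappa_0$ is the projection
$V^{\otimes(m-1)}\to(V/\ell)^{\otimes(r-1)}\otimes V^{\otimes(m-r)}$. So the
kernel of $\kappa_0$ is filtered by bundles of the last type in Corollary
\ref{acyc}. Hence, for $W$ a tensor power of $E$, the map $\kappa_0$ is
surjective on $H^0(G,W\otimes R\Gamma(\X,-))$. By \ref{split} c) the same is
true with $\ell^{-1}$ replaced by $L/L_{N-n}$, which is its direct image on
$\overline\X$.

Let $M$ be the cokernel of $(W\otimes\kappa)^G$. It is a module over $S[x]$,
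with $x$ acting by $u$ on the factor $L$. The action of
$Q=\prod_{j<e}(x-t_j)$ on $L$ factors through $L/L_{N-n}$. By what we have
just shown, $QM=0$.

By Proposition \ref{CM} we have $M=M_0\otimes_{S_0}S$ for an
$S_0[x]$-module $M_0$. Now $Q=(P(x)-P(t_e))/(x-t_e)$ is a monic polynomial
in $t_e$ of degree $e-1$ with coefficients in $S_0[x]$, and
$1,t_e,\dots,t_e^{e-1}$ are part of a basis of $S$ over $S_0$. For
$z\in M_0$, the coefficient of $t_e^{e-1}$ in $Q(z\otimes1)=0$ is $z$. So
$M=0$.\epf

\begin{prop}\label{Y}
The map $k[Y]\to H_0$ is an isomorphism.
\end{prop}

\pf \emph{Step 1: Invariant tensors.} For $m>0$ we have $H_m^G=0$, by the
weight argument in the proof of Theorem \ref{van}. By Proposition \ref{ins},
(\ref{van}.1) and induction on $m$, the $S$-module
$(E^{\otimes m}\otimes H_0)^G$ is spanned by pairing tensors. By (G2) the
map $k[Y]\to H_0$ is surjective. Where the $t_j$ are distinct, $Y$ is the
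homogeneous space $G/\Sp_{2n}^e$, and $\tilde X\to Y$ is smooth and
surjective. So the kernel is $S$-torsion.

Apply this with $(n,e)$ replaced by $(1,N)$. Then $k[Y]$ is the ring
obtained from $k[\fp]$ by adjoining the $N$ roots of $\chi_u$. It is free
over $k[\fp]$ and has no $S$-torsion, so it equals $H_0$. By faithful
flatness, $(E^{\otimes m}\otimes k[\fp])^G$ is spanned by pairing tensors
over the ring generated by the coefficients of $\chi_u$.

Return to general $(n,e)$. Let $I$ be the kernel of
$k[\fp]\otimes S\to H_0$. By (G2) it is spanned by the coordinates of
elements $z\in(E^{\otimes m}\otimes I)^G$. The image of $z$ in
$E^{\otimes m}\otimes k[Y]$ is a torsion element of the $S$-span $\Sigma$ of
the pairing tensors. It therefore suffices to show that $\Sigma$ is free.
This is clear for $m=0$, so let $m>0$.

The module $\Sigma$ is graded and finitely generated. Its rank is the
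dimension of the space of $\Sp_{2n}^e$-invariants in $E^{\otimes m}$. By
semicontinuity this is at least the corresponding dimension $\delta$ over
$\mathbb C$. So it is enough to prove
\begin{equation}\tag{\ref{Y}.1}
\dim_k\Sigma/(t_1,\dots,t_e)\Sigma\leq\delta .
\end{equation}

\emph{Step 2: A generating function.} Let $\phi=(\phi_{ij})$ be a symmetric
$m\times m$ matrix of polynomials in $x$. Then
$\sum_{i,j}(\phi_{ij}(u)\otimes1)\omega\otimes e_i\otimes e_j$ is an
alternating tensor on $E\otimes k^m$. Let
$\Omega(\phi)\in\wedge^*(E\otimes k^m)$ be its exponential, that is, the
vector of all its principal Pfaffians. Let $\Omega_1(\phi)\in E^{\otimes m}$
be the component of multidegree $(1,\dots,1)$. Its coefficients, as a
polynomial in the coefficients of $\phi$, are the pairing tensors up to
sign.

Let $LG$ be the Lagrangian Grassmannian of $k^{2m}$. Let
$\mathcal J\to\fp$ be its Weil restriction from $\cO_\fp[x]/(\chi_u)$, and
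let $\mathcal L$ be the norm of the Pl\"ucker bundle. The matrices $\phi$
modulo $\chi_u$ form a fibrewise dense open cell of the smooth $\fp$-scheme
$\mathcal J$, on which $\mathcal L$ has a standard trivialization. We claim
that $\Omega$ extends to a section of
$\mathcal L\otimes\wedge^*(E\otimes k^m)$ on $\mathcal J$. Where $\chi_u$ is
separable, $E$ is \'etale locally an orthogonal sum of $N$ eigenplanes. There
$\mathcal J=LG^N$, and $\Omega$ is the product of the $N$ Pl\"ucker vectors,
so it extends. What remains has codimension at least two, and the claim
follows.

Pull back to $Y$. There $\mathcal J$ comes from the smooth $S$-scheme
obtained by Weil restriction from $S[x]/(P^n)$. On the cell $\Omega_1$ takes
values in $\Sigma$. As the cell is fibrewise dense, it does so everywhere.
Moreover $\Omega_1(\phi)$ depends only on $\phi$ modulo $P$, because
$P(u)=0$ on $Y$.

\emph{Step 3: Counting sections.} Let $J_r$ be the Weil restriction of $LG$
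from $k[x]/(x^r)$ to $k$. Compose $\Omega_1$ with a linear form on
$\Sigma/(t_1,\dots,t_e)\Sigma$. By Step 2 the result is a function on the
cell of $J_e$ whose pullback to $J_N$ extends to a section of $\cO(N)$, the
pullback of the $N$-th power of the Pl\"ucker bundle. Since $J_N\to J_e$ is
smooth and surjective, the function extends to a section on $J_e$. This
embeds the dual of $\Sigma/(t_1,\dots,t_e)\Sigma$ into the weight space of
$H^0(J_e,\cO(N))$ formed by the functions of multidegree $(1,\dots,1)$ for
the action $\phi_{ij}\mapsto z_iz_j\phi_{ij}$.

The variety $J_e$ is the open orbit in the Schubert variety of the affine
Grassmannian of $\mathrm{GSp}_{2m}$ for $e$ times the minuscule coweight.
This Schubert variety is normal (\cite{Ma}, \cite{F}), and its boundary has
codimension at least two. The line bundle of level $n$ restricts to
$\cO(ne)$ on $J_e$. So $H^0(J_e,\cO(N))$ is the dual of a Demazure module of
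level $n$, whose character does not depend on the characteristic \cite{Ma}.
By \cite{FL} Theorems 1 and 2 it is the character of
$V(n\varpi_m)^{\otimes e}$, where $V(n\varpi_m)$ is the irreducible
representation of $\Sp_{2m}(\mathbb C)$ with highest weight $(n,\dots,n)$.
By skew Howe duality \cite{H},
$$V(n\varpi_m)\cong
\wedge^*(\mathbb C^{2n}\otimes\mathbb C^m)^{\Sp_{2n}} .$$
Under these identifications the constant function has the weight of
$\wedge^0$. So our weight space corresponds to the part of multidegree
$(1,\dots,1)$ of $\wedge^*(\mathbb C^{2N}\otimes\mathbb C^m)^{\Sp_{2n}^e}$,
which has dimension $\delta$. This proves (\ref{Y}.1).\epf

\para\textsc{Proof of Theorem 3:}
We show that $\cO_{\tilde X}\to\R$ is an isomorphism. For $r\geq0$ and
$m=Nr$, antisymmetrization embeds $(\wedge^NE)^{\otimes r}$ in
$E^{\otimes m}$. Compatibly with this, it embeds $(\det V)^r$ as a subbundle
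of $V^{\otimes m}$. Take $r$ large.

The kernel of $\cO_{\tilde X}\to\R$, twisted by $(\det V)^r$, is generated
by global sections. By Serre's theorem each of them comes from an element of
$(\wedge^NE)^{\otimes r}\otimes k[Y]\subset E^{\otimes m}\otimes k[Y]$. This
element maps to zero in $H_m$. By Propositions \ref{ins} and \ref{Y} it is a
sum of insertions. Hence it maps to zero in
$V^{\otimes m}\otimes\cO_{\tilde X}$, and the kernel is zero.

Likewise $\R\otimes(\det V)^r$ is generated by global sections. They lie in
$H_m$, which is a quotient of $E^{\otimes m}\otimes k[Y]$. So they are
sections of $\cO_{\tilde X}\otimes V^{\otimes m}$, and $\cO_{\tilde X}=\R$.

By Proposition \ref{CM} and descent from $S$ to $S_0$, the scheme $X_k$ is
Gorenstein and flat over $\mathbb A^e_k$. Its fibres are therefore
Gorenstein of pure codimension $c$ in $\fq$. By Lemma \ref{dim} and Serre's
criterion they are irreducible and normal.

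Finally we pass to $\Z$. For every prime $p$ the scheme $X_{\mathbb F_p}$ is
reduced and contains $X^\circ_{\mathbb F_p}$ as a dense open subscheme, and
$X^\circ$ is smooth over $\Z$. So $X$ and the closure of its generic fibre
have the same fibre at $p$. The ideal $\mathfrak t$ of $p$-power torsion in
$\cO_X$ thus satisfies $\mathfrak t=p\mathfrak t$, and it is zero. Hence $X$
is flat over $\Z$. By the fibrewise criterion it is flat over
$\mathbb A^e_\Z$.\epf

\begin{thebibliography}{99}
\bibitem{ACR} P. Achar, N. Cooney, S. Riche, \emph{The parabolic exotic
t-structure}, \'Epijournal G\'eom. Alg\'ebrique 2 (2018).
\bibitem{AR} A. Adamovich, G. Rybnikov, \emph{Tilting modules for classical
groups and Howe duality in positive characteristic}, Transform. Groups 1
(1996).
\bibitem{BBM} P. Berthelot, L. Breen, W. Messing, \emph{Th\'eorie de
Dieudonn\'e cristalline II}, Lecture Notes in Math. 930 (1982).
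\bibitem{B} R. Bezrukavnikov, \emph{Cohomology of tilting modules over
quantum groups and t-structures on derived categories of coherent sheaves},
Invent. Math. 166 (2006).
\bibitem{BR} R. Bezrukavnikov, S. Riche, \emph{Affine braid group actions on
derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er.
45 (2012).
\bibitem{DP} P. Deligne, G. Pappas, \emph{Singularit\'es des espaces de
modules de Hilbert, en les caract\'eristiques divisant le discriminant},
Compositio Math. 90 (1994).
\bibitem{F} G. Faltings, \emph{Algebraic loop groups and moduli spaces of
bundles}, J. Eur. Math. Soc. 5 (2003).
\bibitem{FL} G. Fourier, P. Littelmann, \emph{Tensor product structure of
affine Demazure modules and limit constructions}, Nagoya Math. J. 182 (2006).
\bibitem{G} U. G\"ortz, \emph{Topological flatness of local models in the
ramified case}, Math. Z. 250 (2005); numbering as in arXiv:math/0205050.
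\bibitem{H} R. Howe, \emph{Perspectives on invariant theory}, The Schur
lectures, Israel Math. Conf. Proc. 8 (1995).
\bibitem{J} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd
ed., Amer. Math. Soc. (2003).
\bibitem{K} R. Kottwitz, \emph{Points on some Shimura varieties over finite
fields}, J. Amer. Math. Soc. 5 (1992).
\bibitem{KP} H. Kraft, C. Procesi, \emph{Closures of conjugacy classes of
matrices are normal}, Invent. Math. 53 (1979).
\bibitem{Ma} O. Mathieu, \emph{Formules de caract\`eres pour les alg\`ebres
de Kac-Moody g\'en\'erales}, Ast\'erisque 159--160 (1988).
\bibitem{Me} W. Messing, \emph{The crystals associated to Barsotti-Tate
groups}, Lecture Notes in Math. 264 (1972).
\bibitem{MWY} D. Muthiah, A. Weekes, O. Yacobi, \emph{On a conjecture of
Pappas and Rapoport about the standard local model for $\GL_d$}, J. reine
angew. Math. 772 (2021).
\bibitem{NO} P. Norman, F. Oort, \emph{Moduli of abelian varieties}, Ann. of
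Math. 112 (1980).
\bibitem{PR} G. Pappas, M. Rapoport, \emph{Local models in the ramified case
II. Splitting models}, Duke Math. J. 127 (2005).
\bibitem{PRS} G. Pappas, M. Rapoport, B. Smithling, \emph{Local models of
Shimura varieties I. Geometry and combinatorics}, Handbook of moduli III
(2013).
\bibitem{RZ} M. Rapoport, Th. Zink, \emph{Period spaces for $p$-divisible
groups}, Ann. of Math. Studies 141 (1996).
\bibitem{V} I. Vollaard, \emph{On the Hilbert-Blumenthal moduli problem}, J.
Inst. Math. Jussieu 4 (2005).
\bibitem{Y} C.-F. Yu, \emph{Lifting abelian varieties with additional
structures}, Math. Z. 242 (2002).
\end{thebibliography}

\end{document}
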